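# Derivation of the time-dependent Hartree equations for dense Coulomb fermions up to almost the plasma time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ fermions at density $\varrho$ with repulsive Coulomb interaction, without cutoff and without a small coupling constant. We prove that the Hartree equations describe the evolution of Slater determinants for times up to $\varrho^{-1/2-\varepsilon}$, as soon as $\varrho$ exceeds a power of $\log N$. Here $\varrho^{-1/2}$ is the inverse plasma frequency. No semiclassical structure is assumed. The approximation holds for the density in total variation and, under a condition on the initial coherence length, in trace norm. The strongly interacting case $\varrho=N$ had been treated for regular potentials and times of order $N^{-2/3}$. For regular potentials we show that the exact threshold for general Slater determinants is $N^{-1/2}$.

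## 1 Introduction and main results

### 1.1 Introduction

Consider $N$ fermions with Hamiltonian
$$
\sum_{j=1}^N-\tfrac12\Delta_j+\sum_{i<j}\frac1{|x_i-x_j|} \tag{1.1}
$$
at density $\varrho\gg1$. There are two natural scales for the time $\tau$. A particle crosses the interparticle distance in a time $\varrho^{-2/3}$. The electric field reacts to the motion of the charges in the much longer *plasma time* $\varrho^{-1/2}$.

Hoang, Mitrouskas and Pickl [HMP] recently derived the Hartree equations in the strongly interacting regime $\varrho=N$, for orbitals that may vary on the interparticle distance. Their theorem covers regular potentials, multiplication observables and times $\tau=O(N^{-2/3})$. They leave the Coulomb potential open. It is also natural to ask for how long the approximation lasts, since the macroscopic density has no time to change on the scale $N^{-2/3}$.

We treat the Coulomb potential and reach the plasma time up to an arbitrarily small power. We also allow densities far below $N$: the particle number enters our error bound only through a power of $\log N$.

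Measure lengths in units of $\varrho^{-1/3}$ and put $t=\varrho^{2/3}\tau$. The dynamics on $L^2_{\rm a}(\mathbb R^{3N})$ becomes
$$
i\partial_t\Phi_t=H\Phi_t,\qquad H=\sum_{j=1}^N-\tfrac12\Delta_j+g\sum_{i<j}v(x_i-x_j),\qquad v(x)=\frac1{|x|},\quad g=\varrho^{-1/3}. \tag{1.2}
$$
In these units the plasma time and the screening length both equal $g^{-1/2}$.

We take $\Phi_0=\varphi_1\wedge\dots\wedge\varphi_N$ with orthonormal orbitals and put $p_0=\sum_j|\varphi_j\rangle\langle\varphi_j|$. The Hartree equations read
$$
i\partial_tp_t=[-\tfrac12\Delta+g\,v*\rho_t,\;p_t],\qquad \rho_t(x)=p_t(x,x). \tag{1.3}
$$
They are globally well posed and preserve Sobolev regularity [CG, BDF]. We write $\gamma_t$ for the one-particle density matrix of $\Phi_t$, normalized by $\operatorname{Tr}\gamma_t=N$. Thus $0\le\gamma_t\le1$.

### 1.2 Main results

Let $D=-i\nabla$ and $\langle D\rangle=(1+D^2)^{1/2}$.

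**Assumption 1.1.** There are constants $c_r$ such that $\|\langle D\rangle^rp_0\|\le c_r$ in operator norm for all $r\in\mathbb N$.

This says that the occupied momenta are of the order of the Fermi momentum. It implies that $\rho_0$ is bounded. It does not restrict the shape of the system or its structure on the interparticle distance.

We measure coherence over distances larger than $\xi$ by
$$
I(\xi)=\frac1N\iint\min\Big\{1,\frac{|x-y|^2}{\xi^2}\Big\}\,|p_0(x,y)|^2\,dx\,dy .
$$

**Theorem 1.2.** There is an absolute constant $n$ with the following property. Let Assumption 1.1 hold and let $\varepsilon>0$. There is $C$, depending only on $\varepsilon$ and $(c_r)$, such that the following holds for all $N\ge2$, $0<g\le1$ and $t\ge0$.

(a) For every bounded one-particle operator $A$ with bounded commutator $[x,A]$,
$$
\frac1N\big|\operatorname{Tr}A(\gamma_t-p_t)\big|\le Cg^{-\varepsilon}(\log N)^n\Big((g^{1/2}+gt^2)\|A\|+gt\,\|[x,A]\|\Big).
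$$

(b) For every $\xi\ge1$,
$$
\frac1N\|\gamma_t-p_t\|_{\rm tr}\le C\Big(I(\xi)+g^{-\varepsilon}(\log N)^n\,gt\,(\xi+t)\Big)^{1/2}.
$$

Apply the theorem with $\varepsilon/4$, taking multiplication operators in (a) and $\xi=g^{-1/2}$ in (b). This gives the following.

**Corollary 1.3.** Let $0<\varepsilon\le\frac12$, $g\le\min\{1,(\log N)^{-4n/\varepsilon}\}$ and $0\le t\le g^{-1/2+\varepsilon}$. Then
$$
\frac1N\|\rho_{\gamma_t}-\rho_t\|_{L^1}\le Cg^{\varepsilon/2},\qquad \frac1N\|\gamma_t-p_t\|_{\rm tr}\le C\big(I(g^{-1/2})+g^{\varepsilon/2}\big)^{1/2}.
$$

The second theorem concerns regular potentials. It is stated in the unscaled variables of [HMP], with an arbitrary coupling constant $\lambda$.

**Theorem 1.4.** Let $w$ be real and even with $\int(1+|k|^2)|\hat w(k)|\,dk<\infty$. Let $\gamma_\tau$ and $p_\tau$ be the Schrödinger and Hartree evolutions of an arbitrary Slater determinant for the Hamiltonian $\sum_j-\frac12\Delta_j+\lambda\sum_{i<j}w(x_i-x_j)$, $\lambda>0$. Put $\nu=\sqrt{\lambda N}$.

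(a) With $C$ depending only on $w$, for all $\tau\ge0$,
$$
\frac1N\|\gamma_\tau-p_\tau\|_{\rm tr}\le \frac C{\sqrt N}+C\lambda\tau e^{C\nu\tau}\min\Big\{\sqrt N,\ \|[x,p_0]\|_{\rm HS}+\nu^{-1}\|[D,p_0]\|_{\rm HS}\Big\}.
$$

(b) Let $\lambda=1$. There are a radial $w\in C_c^\infty$ and Slater determinants in a fixed ball, with $\|D^rp_0\|\le C_rN^{r/3}$, such that at $\tau=sN^{-1/2}$
$$
\liminf_{N\to\infty}\frac1N\|\gamma_\tau-p_\tau\|_{\rm tr}\ge1-e^{-s^2/2}\qquad\text{for every } s>0.
$$

*Remarks.*

1. For $\varrho=N$, Corollary 1.3 covers all $\tau\le N^{-1/2-\varepsilon}$. On the time scale $\tau=O(N^{-2/3})$, Theorem 1.2(a) gives the rate $N^{-1/6+\varepsilon}$ for the density. The rate in [HMP], for regular potentials, is $N^{-1/24}$.

2. For $\lambda=1$, Theorem 1.4 shows that the Hartree approximation holds for all Slater determinants when $\tau=o(N^{-1/2})$, and that this range cannot be enlarged. If $\|[x,p_0]\|_{\rm HS}\le CN^{1/3}$ and $\|Dp_0\|_{\rm HS}\le CN^{5/6}$, the approximation persists until $\tau=cN^{-1/2}\log N$.

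3. For $\lambda=N^{-1/3}$ and $\tau=O(N^{-1/3})$, Theorem 1.4(a) gives the error $O(N^{-1/6})$ without the commutator conditions of [BPS]. The rate is weaker than the one obtained there under those conditions.

4. Our hypotheses are more restrictive than those of [HMP] in two respects: we start from exact Slater determinants, and Assumption 1.1 involves all momentum moments. For the Coulomb potential we do not reach the plasma time itself, and we do not prove that the approximation fails there.

### 1.3 Initial orbitals: localized and delocalized

Theorem 1.2 covers both classes of orbitals discussed in [HMP].

*Localized orbitals.* Suppose the orbitals have disjoint supports of diameter $O(1)$ and uniformly bounded Sobolev norms. Then Assumption 1.1 holds and $I(\xi)\le C\xi^{-2}$. The density may have variations of order one between neighbouring particles. The theorem follows this structure while each particle travels past $g^{-1/2+\varepsilon}$ others.

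*Delocalized orbitals.* Assumption 1.1 holds if the orbitals have Fourier support in a fixed ball. By elliptic regularity, it also holds for finite-rank Fermi projections $\mathbb 1(-\frac12\Delta+V_{\rm ext}\le0)$ with $V_{\rm ext}$ uniformly bounded in $C^\infty_b$.

In our units, the semiclassical position commutator bound reads $\|[x,p_0]\|_{\rm tr}\le CN$. It gives $\|[e^{iq\cdot x},p_0]\|_{\rm HS}^2\le CN|q|$, and averaging over Gaussian $q$ yields $I(\xi)\le C/\xi$. No smallness of $[D,p_0]$ is needed.

### 1.4 Comparison with earlier work

For Coulomb forces, the results of [FK, PP, BBPPT, P] concern weak couplings, at most $g=N^{-2/3}$ for the data considered here, and times $t=O(1)$. The semiclassical regime is $g=N^{-2/3}$ with $t=O(g^{-1/2})$. It is well understood for regular potentials [EESY, BPS]. For the Coulomb potential, the result of [PRSS] is conditional on bounds for the Hartree–Fock solution. The result of [CLS] concerns regular mixed states and requires a cutoff or a shrinking time interval.

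Bounds independent of $N$ at high density were proved in [FPS] for regular potentials and semiclassical data. Mean-field estimates uniform in Planck's constant, for Lipschitz or smoother forces, appear in [GP1, GLW]. The Coulomb result of [GP2] gives weak convergence to a monokinetic classical limit and does not resolve the interparticle distance. The classical Coulomb mean-field limit was recently obtained for short times in [HL]. We know of no earlier result that covers the regime of Corollary 1.3.

Our proof uses several known ideas. The gauge transformation is a one-particle variant of the one in [HMP]. The modulated Coulomb energy and its transport estimate go back to [S]; see [GP2, R] for quantum and sharp versions. Measuring field fluctuations along the mean-field flow is in the spirit of Loeper's stability estimate [L]. The proof of Theorem 1.4(a) combines the quantum empirical measure of [GP1] with the counting and commutator arguments of [PP, BPS]. The new ingredient is the two-time energy functional of Section 3.

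## 2 Preparations

### 2.1 Notation

Fix an integer $m\ge10$ and put
$$
\ell=g^{-1/2},\qquad K=\ell^{1/(m-1)},\qquad \kappa=K\log(2N),\qquad T=c\,\ell\,\kappa^{-n_0}.
$$
Here $n_0\ge1$ is a large absolute constant and $c>0$ is small. Except in Section 4.2, all times lie in $[0,T]$.

We write $a\preceq b$ if $a\le C\kappa^nb$. The constant $C$ may depend on $m$ and $(c_r)$, but **the exponent $n$ is absolute**. At the end we choose $m$ large in terms of $\varepsilon$.

The function $\chi$ is smooth, radial and nonincreasing, with $\chi(k)=1$ for $|k|\le1$ and $\chi(k)=0$ for $|k|\ge2$. The *spectrum* of a function is the support of its Fourier transform. For a many-body operator, $\langle\cdot\rangle$ denotes its expectation. Norms of vector-valued commutators are summed over components.

We use $d\Gamma(A)=\sum_jA_j$, $\Gamma(R)=R^{\otimes N}$ and the fermionic operators $a(\cdot)$, $a^*(\cdot)$, $a_x$. On antisymmetric functions,
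$$
\|a(\beta)\|\le\|\beta\|,\qquad \|d\Gamma(A)\|\le\|A\|_{\rm tr},\qquad \int\|a(O\delta_x)\Psi\|^2dx=\langle d\Gamma(OO^*)\rangle_\Psi. \tag{2.1}
$$

Let $\|O\|_{(r)}=\|\langle D\rangle^rO\langle D\rangle^r\|$. By Sobolev embedding, $\sup_x\|O\delta_x\|+\sup_x\|O^*\delta_x\|\le C\|O\|_{(2)}$. We call $O$ *smoothing of size $M$* if
$$
\|O\|_{(r)}\le C_r\kappa^{n(r+1)}M\qquad\text{for all }r\ge0,
$$
with $n$ absolute. The interpolation inequality $\|O\|_{(r)}\le\|O\|^{1-1/m}\|O\|_{(mr)}^{1/m}$ and the bound $\ell^{1/m}\le K$ give the following principle:
$$
\text{if }\|O\|\preceq M\text{ and }O\text{ is smoothing of size }\ell^2M,\text{ then }O\text{ is smoothing of size }M. \tag{2.2}
$$
Writing a Fourier multiplier as an average of translations gives
$$
\|[h(D),O]\|_{(r)}\le C\,\||z|\check h\|_{L^1}\,\|[D,O]\|_{(r)}. \tag{2.3}
$$

### 2.2 Gauge transformation and estimates on the Hartree solutions

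Split the mean-field potential at the screening length:
$$
g\,v*\rho_t=V^{\rm mac}_t+V_t,\qquad V^{\rm mac}_t=g\,\chi(\ell D)\,v*\rho_t .
$$
Let $S_t$ solve $\partial_tS+\frac12|\nabla S|^2+V^{\rm mac}=0$ with $S_0=0$, and set $u=\nabla S$. The gauged projection $\omega_t=e^{-iS_t}p_te^{iS_t}$ has density $\rho_t$ and satisfies
$$
i\partial_t\omega=[\tfrac12\langle D\rangle^2+L,\omega],\qquad L=\tfrac12(u\cdot D+D\cdot u)+V. \tag{2.4}
$$
The next lemma is proved in the appendix.

**Lemma 2.1.** A smooth solution $S$ exists on $[0,T]$. The functions $u$ and $\nabla V$ vanish at infinity, and for all $r\ge1$
$$
\begin{gathered}
\|u\|_\infty\le CN/\ell,\qquad \|\nabla^ru\|_\infty\le C_r\ell^{-r},\qquad \|\langle D\rangle^r\omega_t\|\le C_r,\\
\|\nabla V\|_\infty\le C/\ell,\qquad \|\nabla^{r+1}V\|_\infty\le C_r\ell^{-2}\log(2\ell).
\end{gathered}
$$

In particular, $\rho_t$ is bounded. The continuity equation has the form
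$$
\partial_t\rho=-\operatorname{div}(u\rho+J),\qquad \|J\|_{H^r}\le C_r\sqrt N. \tag{2.5}
$$
Indeed, each derivative of the gauged current $J$ is $O(1)$ in $L^\infty$ and $O(N)$ in $L^1$. The Leibniz rule gives
$$
\pm i[L,\langle D\rangle^{2r}]\le C_r\ell^{-1}\langle D\rangle^{2r}. \tag{2.6}
$$
Hence the propagator of $L+h(D)$ is uniformly bounded on every $H^r$, $r\in\mathbb Z$, for any real Fourier multiplier $h$ used below.

### 2.3 The gauged many-body dynamics

Write $v=v_0+v_\flat+v_\sharp$ with $v_0=\chi(N^2D)v$ and $v_\sharp=(1-\chi(D/K))v$. Then $\hat v_\flat\ge0$, and $v_\flat$ has spectrum in
$$
\mathcal A=\{N^{-2}\le|k|\le2K\}.
$$
Moreover,
$$
\begin{gathered}
|v_0|+|x||\nabla v_0|\le CN^{-2},\qquad |v_\sharp|+|x||\nabla v_\sharp|\le C|x|^{-1}\langle x\rangle^{-4},\\
v_\flat(0)+\|\nabla^2v_\flat\|_{L^1}\preceq1 .
\end{gathered} \tag{2.7}
$$

Given a density $\rho$, let $\sigma=\sum_j\delta_{x_j}-\rho$ and define the multiplication operators
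$$
\mathcal E_\flat=\iint v_\flat(x-y)\,d\sigma\, d\sigma,\qquad \mathcal E_\sharp=\iint_{x\ne y}v_\sharp(x-y)\,d\sigma\, d\sigma,\qquad \mathcal F=\mathcal E_\flat+N .
$$
Unless indicated otherwise, $\rho$ is the Hartree density at the current time. Put $W=\frac g2(\mathcal E_\flat+\mathcal E_\sharp)$, and let $\Psi_t$ solve
$$
i\partial_t\Psi=\big(d\Gamma(\tfrac12\langle D\rangle^2+L)+W\big)\Psi,\qquad \Psi_0=\Phi_0. \tag{2.8}
$$

Up to scalars, this is the equation for $\Gamma(e^{-iS_t})\Phi_t$ with the term $\frac g2\iint v_0\,d\sigma\, d\sigma$ omitted. That term is smooth and has norm at most $Cg$. Thus $\Psi\in C(H^2)\cap C^1(L^2)$, and for some phase $\theta(t)$
$$
\|\Psi_t-e^{i\theta(t)}\Gamma(e^{-iS_t})\Phi_t\|\le Cgt. \tag{2.9}
$$
Commutators of unbounded many-body operators are understood as forms on $H^2$.

### 2.4 Strategy of the proof

The main task is to prove $\langle\mathcal F\rangle\preceq N$. This says that the fluctuation of the electric field stays as small as the field of a nearest neighbour. The theorem then follows by testing against observables that move with the Hartree flow.

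The usual modulated energy cannot give this bound. It contains the kinetic energy relative to $u$, which is of order $N$, whereas we need precision $gN$. We therefore keep only the kinetic energy of *fast* particles, those with $|D|\gtrsim K$. Its balance with the potential energy takes care of the Coulomb singularity.

The time derivative now contains the work done by the fluctuating field on the slow particles. To remove this term, we let the slow particles stream from the current time $s$ to a later time $t$ before evaluating the field energy. What remains is a commutator of two field energies. Streaming turns a force into a displacement, which costs a factor $\ell$. The Pauli principle bounds the density of the slow particles on which this force acts. The resulting Grönwall rate is $g\ell=\ell^{-1}$, up to powers of $\kappa$.

The estimates of Section 5 are independent of Sections 3 and 4 and are used freely below.

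## 3 Auxiliary dynamics

### 3.1 Definition and one-particle estimates

Decompose the kinetic energy as
$$
\tfrac12\langle D\rangle^2=\Lambda+\Theta,\qquad \Lambda=\tfrac12\langle D\rangle^2\chi(D/4K),
$$
and put $Q=\mathbb 1(|D|\ge K/4)$. The symbol of $\Theta$ vanishes for $|k|\le4K$.

Let $\mathcal T(t,s)$ and $\widetilde U(t,s)$ be the propagators of $L$ and $\Lambda+L$. For $s\le t$ define
$$
R=R_{t,s}=\mathcal T(s,t)\,\widetilde U(t,s).
$$
This unitary streams the slow particles relative to the macroscopic flow. It is uniformly bounded on all Sobolev spaces, as is its inverse, and
$$
R_{s,s}=1,\qquad i\partial_sR=LR-R(\Lambda+L). \tag{3.1}
$$

**Lemma 3.1.** Let $X=R^*xR$. The operators $R-1$ and $[D_j,X_i-x_i]$ are smoothing of size $1$. The operators $X_i-x_i$ and $[x_j,X_i]$ are smoothing of size $\ell$.

*Proof.* We have
$$
R-1=-i\int_s^t\mathcal T(s,t')\Lambda\widetilde U(t',s)\,dt',
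$$
so $R-1$ is smoothing of size $\ell$. Since $\|R-1\|\le2$, the first claim follows from (2.2).

Fix $i$. For $s'\in[s,t]$ put
$$
f_{s'}=\mathcal T(s,s')^*x_i\mathcal T(s,s'),\qquad A_{s'}=\widetilde U(t,s')^*f_t\widetilde U(t,s'),\qquad O_{s'}=A_{s'}-f_{s'} .
$$
The operator $f_{s'}$ is multiplication by a component of the flow map of $u$. All its derivatives of order at least one are uniformly bounded. We have $A_s=X_i$ and $f_s=x_i$. Since $\partial_{s'}f=-i[L,f]$,
$$
O_{s'}=\int_{s'}^t\widetilde U(t',s')^*\,i[\Lambda,f_{t'}]\,\widetilde U(t',s')\,dt' .
$$
The kernel of $[\Lambda,f]$ is $\check\Lambda(x-x')(f(x')-f(x))$. Schur's test, applied to its derivatives, shows that it is smoothing of size $1$. Hence $O_{s'}$ is smoothing of size $\ell$.

For $Z\in\{x_j,D_j\}$, the commutator $[Z,A_{s'}]$ solves
$$
\partial_{s'}[Z,A]=-i[\Lambda+L,[Z,A]]-i\big[[Z,\Lambda+L],A\big], \tag{3.2}
$$
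where
$$
[x_j,\Lambda+L]=i(\partial_j\Lambda+u_j),\qquad [D_j,\Lambda+L]=-i\big(\partial_ju\cdot D-\tfrac i2\partial_j\operatorname{div}u+\partial_jV\big).
$$
Since $u$ is bounded, the commutator norms below are finite a priori.

*A crude bound.* The operator $[\partial_j\Lambda,A]$ is smoothing of size $\ell$. By (5.2),
$$
\|[u,A]\|_{(r)}=\|[u,O]\|_{(r)}\le C_r\kappa\ell^{-1}\big(\|O\|_{(r)}+\|[x,A]\|_{(r)}\big).
$$
Duhamel's formula for (3.2) and Grönwall's inequality show that $[x,A_{s'}]$ is smoothing of size $\ell^2$.

*The sharp bound.* Put $y(s')=1+\|[D,A_{s'}]\|+\ell^{-1}\|[x,A_{s'}]\|$, so that $y(t)\le C$. By (2.3) and (5.2),
$$
\begin{gathered}
\|[\partial_j\Lambda,A]\|+\|[u_j,A]\|\preceq y,\\
\|[\partial_ju,A]\|+\|[\partial_j\operatorname{div}u,A]\|+\|[\partial_jV,A]\|\preceq y/\ell .
\end{gathered}
$$
The operator $[\partial_ju,A]=[\partial_ju,O]$ is smoothing of size $1$, hence of size $y/\ell$ by (2.2). Therefore
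$$
\|[\partial_ju\cdot D,A]\|\le\|\partial_ju\cdot[D,A]\|+\|[\partial_ju,A]\cdot D\|\preceq y/\ell .
$$
Now (3.2) gives $y(s')\le C+C\kappa^n\ell^{-1}\int_{s'}^ty$. For $n_0$ large this yields $y\le C$. A final application of (2.2) proves the claims about $[x_j,X_i]$ and $[D_j,X_i-x_i]$. ∎

For an integrable kernel $\zeta$, put
$$
|\zeta|_*=\|\zeta\|_{L^1}+\sup_k\langle k\rangle|\hat\zeta(k)| .
$$
Consider a linear map $f\mapsto B(f)$ from functions with spectrum in $\mathcal A$ to operators. We call it *admissible of size $M$* if
$$
B(f)=\int O_\theta\,(\zeta_\theta*\nabla f)\,O'_\theta\,d\theta,\qquad \int\|O_\theta\|_{(2)}\,|\zeta_\theta|_*\,\|O'_\theta\|_{(2)}\,d\theta\preceq M, \tag{3.3}
$$
for some measure $d\theta$. Here the middle factor is a multiplication operator. We may take the kernels to be real.

Let $\hat\eta=\sqrt{\hat v_\flat}$ and $\eta_y=\eta(\cdot-y)$. Then $\int\eta_y(x)\eta_y(x')\,dy=v_\flat(x-x')$.

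The identity $OhO'=\int h(x)\,|O\delta_x\rangle\langle O'^*\delta_x|\,dx$ has two consequences for admissible maps. First,
$$
\|B(f)\|_{\rm tr}\preceq M\|\nabla f\|_{L^1}. \tag{3.4}
$$
Second, convolution with $\zeta*\nabla\eta$ has norm at most $C|\zeta|_*$ on Hilbert-space-valued $L^2$. So for a linear map $\Xi$ from operators to a Hilbert space,
$$
\int\|\Xi(B(\eta_y))\|^2dy\preceq M^2\sup_{\|O\|_{(2)},\|O'\|_{(2)}\le1}\int\big\|\Xi\big(|O\delta_x\rangle\langle O'\delta_x|\big)\big\|^2dx. \tag{3.5}
$$

**Lemma 3.2.** Let $B(f)=R^*fR-f$. Then $B(f)$ and $[x_i,B(f)]$ are admissible of size $\ell$. The maps $[\Theta,B(f)]$ and $\langle D\rangle^{-6}[\Theta,f]\langle D\rangle^{-6}$ are admissible of size $1$.

*Proof.* It suffices to have smoothing on one side in (3.3). Suppose that $O'$ is smoothing and that $O$ loses at most one derivative. Write
$$
Of'O'=(O\langle D\rangle^{-6})\,\langle D\rangle^6f'O',\qquad f'=\zeta*\nabla f,
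$$
and expand $\langle D\rangle^6f'$ by the Leibniz rule. Since $f$ has spectrum in $|k|\le2K$, a derivative on $f'$ can be absorbed in the kernel at a cost $CK$. The result has the form (3.3). The mirrored case is the same.

Lemma 5.1 therefore shows that $[f,A]$ is admissible of size $M$ whenever $A$ and $[x,A]$ are smoothing of size $M$. This remains true after multiplication by $R$ or $R^*$ on either side. We apply this observation three times.

First, $B(f)=R^*[f,R-1]$ and $[x,R-1]=R(X-x)$. By Lemma 3.1, the size is $\ell$.

Second, $[x_i,B(f)]=R^*[N_i,f]R$ with
$$
N_i=Rx_iR^*-x_i=-R(X_i-x_i)R^*,\qquad [x_j,N_i]=R[X_j,x_i]R^* .
$$
Again the size is $\ell$.

Third, put $N_\Theta=R\Theta R^*-\Theta=[R-1,\Theta]R^*$. Then
$$
[\Theta,B(f)]=R^*[N_\Theta,f]R+(R^*-1)[\Theta,f]R+[\Theta,f](R-1),
$$
$$
[x,N_\Theta]=R[X-x,\Theta]R^*+\big(R[x,\Theta]R^*-[x,\Theta]\big).
$$
Both $N_\Theta$ and $[x,N_\Theta]$ are smoothing of size $1$. For $[X-x,\Theta]$, this follows from $\Theta=\frac12\langle D\rangle^2-\Lambda$, (2.3) and the bound on $[D,X-x]$. The other terms contain a factor $R-1$ or $R^*-1$.

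Finally,
$$
[\Theta,f]=-\tfrac i2(D\cdot\nabla f+\nabla f\cdot D)-[\Lambda,f],
$$
and $\Lambda$ and $[x,\Lambda]$ are smoothing of size $1$. This handles the two remaining terms in $[\Theta,B(f)]$ and proves the last claim. ∎

### 3.2 Field fluctuations and kinetic energy of fast particles

We measure the kinetic energy of the fast particles by
$$
\Omega=(\Omega_1^{-1}+\Omega_2^{-1})^{-1},\qquad \Omega_1=g\langle D\rangle^{2m},\qquad \Omega_2=\tfrac12\langle D\rangle^2 .
$$
Since $g=K^{2-2m}$, the symbols of $\Omega$ and $\Upsilon=\Omega-\Theta$ satisfy, with $y=\langle k\rangle/K$,
$$
\begin{gathered}
\Omega\simeq\langle k\rangle^2\min\{1,y^{2m-2}\},\qquad \langle D\rangle^2Q\le C\Omega,\\
|\Upsilon|+|\nabla\Upsilon|\le C\langle k\rangle^2\min\{y,y^{-1}\}^{2m-2}.
\end{gathered} \tag{3.6}
$$

The quadratic form of $\Omega$ at $\psi$ is the minimum of $\langle\psi_1,\Omega_1\psi_1\rangle+\langle\psi_2,\Omega_2\psi_2\rangle$ over decompositions $\psi=\psi_1+\psi_2$. By (2.6), the unitary $e^{i\tau L}$ increases both forms by at most a factor $e^{C|\tau|/\ell}$. Hence
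$$
\pm i[L,\Omega]\le C\ell^{-1}\Omega. \tag{3.7}
$$

**Proposition 3.3.** For $0\le s\le T$,
$$
\langle d\Gamma(\Omega)\rangle_{\Psi_s}+g\langle\mathcal F\rangle_{\Psi_s}\preceq gN .
$$

*Proof.* For $s\le t\le T$, put $\Psi'=\Gamma(R)\Psi_s$ and let $\rho'$ be the density of $R\omega_sR^*$. This density is bounded and has integral $N$. Define
$$
G_{t,s}=\frac g2\,\Gamma(R)^*\mathcal E_\flat[\rho']\,\Gamma(R)=\frac g2\int Y_y^2\,dy,
$$
where
$$
Y_y=d\Gamma(A_y)-\operatorname{Tr}A_y\omega_s,\qquad A_y=R^*\eta_yR=\eta_y+B(\eta_y).
$$
Note that $\int A_y^2\,dy=v_\flat(0)$ and $W=G_{s,s}+\frac g2\mathcal E_\sharp$. Our functional is
$$
\mathcal M_{t,s}=d\Gamma(\Omega)+\tfrac g2\mathcal E_\sharp+G_{t,s},\qquad 
\mathfrak e(s)=\sup_{t\in[s,T]}\langle\mathcal M_{t,s}\rangle_{\Psi_s}+\tfrac g2C_1N,
$$
with $C_1$ from Lemma 5.2.

Taking $t=s$ gives $\mathfrak e(s)\ge\langle d\Gamma(\Omega)\rangle+\frac g2\langle\mathcal R\rangle$, where $\mathcal R$ is defined in that lemma. In particular, $\mathfrak e$ controls $g\langle|\mathcal E_\sharp|\rangle$, and hence $\langle G_{t,s}\rangle$ for every $t$. Altogether,
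$$
gN+\langle d\Gamma(\Omega)\rangle+g\langle\mathcal R\rangle+g\langle\mathcal F\rangle+g\langle\mathcal F[\rho']\rangle_{\Psi'}\preceq\mathfrak e(s). \tag{3.8}
$$

At $s=0$ we have $\operatorname{Tr}\Omega p_0\le CgN$. The two-particle density of a Slater determinant is at most $\rho_0\otimes\rho_0$, so $\langle\mathcal E_\sharp\rangle\le CN$. The variance of $d\Gamma(A_y)$ in $\Phi_0$ is at most $\operatorname{Tr}A_y^2p_0$, so $\langle G_{t,0}\rangle\le\frac g2v_\flat(0)N$. Thus $\mathfrak e(0)\preceq gN$.

It now suffices to prove
$$
\Big|\frac d{ds}\langle\mathcal M_{t,s}\rangle\Big|\preceq\ell^{-1}\mathfrak e(s). \tag{3.9}
$$
Indeed, we can then integrate, take the supremum over $t$ and apply Grönwall's inequality with $n_0$ large.

By (2.4), (2.8) and (3.1),
$$
\begin{aligned}
i\partial_s\Psi'&=d\Gamma(L)\Psi'+\Gamma(R)\big(d\Gamma(\Theta)+W\big)\Psi_s,\\
i\partial_s(R\omega R^*)&=[L,R\omega R^*]+R[\Theta,\omega]R^* .
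\end{aligned}
$$
The slow kinetic energy $\Lambda$ has disappeared from these equations. In the derivative of $\langle\mathcal M_{t,s}\rangle$, the two commutators of $d\Gamma(\Theta)$ with $\mathcal E_\sharp$ cancel. The derivative is therefore the sum of
$$
\begin{aligned}
\mathrm{(I)}&=\langle d\Gamma(i[L,\Omega])\rangle+\tfrac g2\langle\mathcal K_\sharp\rangle+\tfrac g2\langle\mathcal K_\flat[\rho']\rangle_{\Psi'},\\
\mathrm{(II)}&=\langle i[W,d\Gamma(\Upsilon)]\rangle+\tfrac g2\langle i[d\Gamma(\Lambda),\mathcal E_\sharp]\rangle,\\
\mathrm{(III)}&=\langle i[d\Gamma(\Theta),G_{t,s}-G_{s,s}]\rangle,\\
\mathrm{(IV)}&=\langle i[W,G_{t,s}]\rangle,\\
\mathrm{(V)}&=g\Big\langle\int(v_\sharp*\sigma)\operatorname{div}J\Big\rangle-g\int\langle Y_y\rangle\operatorname{Tr}\big(i[\Theta,A_y]\omega\big)\,dy .
\end{aligned}
$$
The transport terms $\mathcal K_\flat$ and $\mathcal K_\sharp$ are defined in (5.3). We estimate the five terms in turn.

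**Term (I).** By (3.7), Lemma 5.2(c) and (3.8), this term is $\preceq\mathfrak e/\ell$.

**Term (II).** Write $\sigma_w^{(i)}=w*(\sigma-\delta_{x_i})$. Let $w$ be as in Lemma 5.3 and let $O$ be a Fourier multiplier. Then
$$
\langle\Psi,\sigma_w^{(i)}(x_i)O_i\Psi\rangle=\langle Q_i\Psi,\sigma^{(i)}_w(x_i)O_i\Psi\rangle+\langle\sigma^{(i)}_w(x_i)(1-Q_i)\Psi,O_i\Psi\rangle. \tag{3.10}
$$
Suppose that $\|O\|_{(2)}\preceq1$ and $|O|^2\preceq\Omega$. Apply Lemma 5.3(a) to $O$ and to $1-Q$, and use $Q\le C\Omega$. The sum of (3.10) over $i$ is then
$$
\preceq\langle\mathcal F\rangle^{1/2}\langle d\Gamma(\Omega)\rangle^{1/2}.
$$

By (5.5), $\langle[W,d\Gamma(\Upsilon)]\rangle$ is $g$ times an integral of such sums and their adjoints. In them, $O=\Upsilon$ or $O=i\partial_j\Upsilon(D-q_\theta)$. By (3.6), these multipliers satisfy the two hypotheses up to a fixed power of $\langle q_\theta\rangle$, which is integrable by (5.1).

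For the second term in (II), we have $w=v_\sharp$ and $O=\Lambda$. Since $v_\sharp$ has spectrum in $|k|\ge K$, multiplication by $\sigma_w^{(i)}$ maps the range of $1-Q$ into that of $Q$. We may therefore replace $\Lambda$ by $Q\Lambda$ in the last term of (3.10), and $|Q\Lambda|^2\preceq\Omega$. Hence
$$
|\mathrm{(II)}|\preceq g\,\langle\mathcal F\rangle^{1/2}\langle d\Gamma(\Omega)\rangle^{1/2}\preceq\mathfrak e/\ell .
$$

**Term (III).** Let $Y^{(i)}_y=Y_y-(A_y)_i$. Since $\int A_y^2\,dy$ is a scalar,
$$
[d\Gamma(\Theta),G_{t,s}]=g\sum_i\int[\Theta,A_y]_i\,Y_y^{(i)}\,dy .
$$
Subtracting the same expression at $t=s$ gives
$$
[d\Gamma(\Theta),G_{t,s}-G_{s,s}]=g\sum_i\int[\Theta,B(\eta_y)]_i\,Y_y^{(i)}dy+g\sum_i[\Theta_i,\phi^{(i)}(x_i)], \tag{3.11}
$$
where
$$
\phi^{(i)}(x)=\sum_{j\ne i}B(v_\flat(\cdot-x))_j-\operatorname{Tr}B(v_\flat(\cdot-x))\omega .
$$

For the first term in (3.11), use $(1-Q)\Theta=0$ to write
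$$
[\Theta,B]=Q[\Theta,B]+(1-Q)[\Theta,B]Q,
$$
and insert the representation of size $1$ from Lemma 3.2. After integration in $y$, the expectation is an integral of terms
$$
g\int\big\langle a(QO\delta_x)\Psi,\ \Gamma(R)^*\sigma'_w(x)\Gamma(R)\,a(O'\delta_x)\Psi\big\rangle\,dx
$$
and their complex conjugates. Here $w=\zeta*\nabla v_\flat$, the operator $\sigma_w'$ is formed with $\rho'$, and $O,O'$ are controlled in $\|\cdot\|_{(2)}$.

We have $\Gamma(R)a(O'\delta_x)\Psi=a(RO'\delta_x)\Psi'$. So (2.1) and Lemma 5.3(a) bound this contribution by
$$
C\kappa^n\,g\,\langle d\Gamma(Q)\rangle^{1/2}\langle\mathcal F[\rho']\rangle_{\Psi'}^{1/2}\preceq\mathfrak e/\ell .
$$

For the second term in (3.11), note that $\phi^{(i)}(x)$ acts on functions that are antisymmetric in the other $N-1$ variables. By (2.1), (3.4) and (2.7),
$$
\sup_x\|\nabla\phi^{(i)}(x)\|\preceq\ell\,\|\nabla^2v_\flat\|_{L^1}\preceq\ell .
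$$
As a function of $x$, $\phi^{(i)}$ has spectrum in $|k|\le2K$. Consequently $[\Theta,\phi^{(i)}]=Q[\Theta,\phi^{(i)}]Q$. Using $\Theta=\frac12\langle D\rangle^2-\Lambda$ and (2.3), we bound this contribution by
$$
C\kappa^n g\ell\,\langle d\Gamma(\langle D\rangle^2Q)\rangle\preceq\mathfrak e/\ell .
$$

**Term (IV).** The operator $W$ commutes with $d\Gamma(\eta_y)$, so
$$
\mathrm{(IV)}=g\operatorname{Re}\int\big\langle Y_y\Psi,\ i[W,d\Gamma(B(\eta_y))]\Psi\big\rangle\,dy .
$$
Apply (5.5) with $A=B(\eta_y)$. By Lemma 3.2, each map $f\mapsto B(f)^\theta$ is admissible of size $\ell\langle q_\theta\rangle^8$.

On a rank-one operator $|\alpha\rangle\langle\beta|$, the two terms in (5.5) become $b^*(\alpha)a(\beta)$ and $a^*(\alpha)b(\beta)$, with $b$ as in Lemma 5.3. So (3.5) and Lemma 5.3(b) give
$$
\int\big\|[W,d\Gamma(B(\eta_y))]\Psi\big\|^2dy\preceq g^2\ell^2\langle\mathcal F\rangle=g\langle\mathcal F\rangle .
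$$
Since $\int\|Y_y\Psi\|^2dy\preceq\mathfrak e/g$, we obtain $|\mathrm{(IV)}|\preceq\mathfrak e/\ell$.

**Term (V).** By Lemma 5.2(b), $\|v_\sharp*\sigma\|_2^2\preceq\mathcal F$. Only frequencies $|k|\ge K$ of $\operatorname{div}J$ contribute. By (2.5), this part of $\operatorname{div}J$ has $L^2$ norm at most $CK^{-m}\sqrt N\le C\sqrt{gN}$. The first term in (V) is therefore $\preceq\mathfrak e/\ell$.

For the second term, put
$$
\hat\omega=\langle D\rangle^6\omega\langle D\rangle^6,\qquad C_y=\langle D\rangle^{-6}[\Theta,A_y]\langle D\rangle^{-6}.
$$
By Lemma 3.2, $C_y$ is the value at $\eta_y$ of an admissible map of size $1$. Since $(1-Q)C_y(1-Q)=0$,
$$
\operatorname{Tr}[\Theta,A_y]\omega=\operatorname{Tr}C_yE,\qquad E=Q\hat\omega+(1-Q)\hat\omega Q .
$$
Lemma 2.1 gives $\|E\|_{\rm HS}\le CK^{-m}\sqrt N$. Moreover,
$$
\int|\langle O'\delta_x,EO\delta_x\rangle|^2dx\le C\|E\|_{\rm HS}^2\qquad\text{if }\|O\|_{(2)},\|O'\|_{(2)}\le1 .
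$$
Thus (3.5) yields $\int|\operatorname{Tr}[\Theta,A_y]\omega|^2dy\preceq gN$. By Cauchy–Schwarz, the second term in (V) is also $\preceq\mathfrak e/\ell$.

This proves (3.9), and the proposition follows from (3.8). ∎

## 4 Proofs of the main results

We use the following inequality for operators $0\le a,b\le1$ of trace $N$:
$$
\|a-b\|_{\rm tr}\le\|\sqrt a-\sqrt b\|_{\rm HS}\,\|\sqrt a+\sqrt b\|_{\rm HS}\le\sqrt{8N\,(N-\operatorname{Tr}ab)} . \tag{4.1}
$$

### 4.1 Proof of Theorem 1.2

Let $\tilde\gamma_t$ be the one-particle density matrix of $\Psi_t$. By (2.9),
$$
\|\tilde\gamma_t-e^{-iS_t}\gamma_te^{iS_t}\|_{\rm tr}\le CNgt. \tag{4.2}
$$

**Lemma 4.1.** Let $A_s$ solve $i\partial_sA=[\frac12D^2+L,A]$ on $[0,t]$. Suppose that at $s=0$ or at $s=t$, the operator $A_s$ is smoothing of size $1$ and $[x,A_s]$ is smoothing of size $\xi\ge1$. Then
$$
|\operatorname{Tr}A_t(\tilde\gamma_t-\omega_t)|\preceq Ngt\,(\xi+t).
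$$

*Proof.* By (2.6), $A_s$ is smoothing of size $1$ for all $s$. The equation for $[x,A_s]$ has the source $[D+u,A_s]$. Here $[D,A_s]$ is smoothing of size $1$, and $[u,A_s]$ is bounded by (5.2). Grönwall's inequality shows that $[x,A_s]$ is smoothing of size $\xi+t$.

By (5.5), Lemma 5.3(a) and Proposition 3.3,
$$
\Big|\frac d{ds}\operatorname{Tr}A_s(\tilde\gamma_s-\omega_s)\Big|=|\langle[W,d\Gamma(A_s)]\rangle|\preceq g(\xi+t)\sqrt N\,\langle\mathcal F\rangle^{1/2}\preceq gN(\xi+t).
$$
Integrate and use $\tilde\gamma_0=\omega_0$. ∎

*Part (a).* Let $t\le T$ and $\|A\|=1$. Put $A'=e^{-iS_t}Ae^{iS_t}$ and $\Pi=\chi(D/K)$. Then $\|[x,A']\|=\|[x,A]\|$. Lemma 4.1 applies to $A_t=\Pi A'\Pi$ with $\xi=1+\|[x,A]\|$.

Proposition 3.3 gives $\operatorname{Tr}Q\tilde\gamma_t\preceq gN$, so
$$
|\operatorname{Tr}(A'-\Pi A'\Pi)\tilde\gamma_t|\le2\sqrt{N\operatorname{Tr}Q\tilde\gamma_t}\preceq Ng^{1/2}.
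$$
The same bound holds for $\omega_t$ by Lemma 2.1. Together with (4.2) and $gt\le g^{1/2}+gt^2$, this gives
$$
N^{-1}|\operatorname{Tr}A(\gamma_t-p_t)|\preceq g^{1/2}+gt^2+gt\,\|[x,A]\| .
$$

*Part (b).* Let $t\le T$. Let $A_0$ be the average of $e^{iq\cdot x}p_0e^{-iq\cdot x}$ over a centred Gaussian $q$ with covariance $\xi^{-2}$. Its kernel is $p_0(x,y)e^{-|x-y|^2/2\xi^2}$. Thus
$$
0\le A_0\le1,\qquad \operatorname{Tr}A_0=N,\qquad \operatorname{Tr}A_0p_0\ge N(1-I(\xi)).
$$
By Assumption 1.1, $A_0$ is smoothing of size $1$. Integration by parts in $q$ shows that $[x,A_0]$ is smoothing of size $\xi$.

We have $\operatorname{Tr}A_t\omega_t=\operatorname{Tr}A_0p_0$. Lemma 4.1 therefore gives
$$
N-\operatorname{Tr}A_t\tilde\gamma_t\le NI(\xi)+C\kappa^nNgt(\xi+t).
$$
Apply (4.1) to the pairs $(\tilde\gamma_t,A_t)$ and $(A_t,\omega_t)$, and then use (4.2). This proves (b) with $\kappa^n$ in place of $g^{-\varepsilon}(\log N)^n$.

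Finally, increase $n$ so that $n\ge2n_0$. Choose $m$ so large that $K^n=g^{-n/(2m-2)}\le g^{-\varepsilon}$. This proves both bounds for $t\le T$. For $t>T$ we have $\kappa^ngt^2\ge c^2$, so both bounds hold trivially for large $C$. ∎

### 4.2 Proof of Theorem 1.4

*Part (a).* Write $e_k=e^{ik\cdot x}$, normalize $w=\int\hat w(k)e_k\,dk$, and put $\mathsf N_s(A)=d\Gamma(A)-\operatorname{Tr}Ap_s$. Up to a scalar, the Hamiltonian is the second-quantized Hartree Hamiltonian plus
$$
W=\frac\lambda2\int\hat w(k)\,\mathsf N_s(e_k)\mathsf N_s(e_{-k})\,dk .
$$

Let $A_s$ evolve by the Hartree flow. In the operator or Hilbert–Schmidt norm, we have $\|[e_k,A]\|\le|k|\,\|[x,A]\|$. As in [BPS], it follows that
$$
\Big|\frac d{ds}\|[x,A_s]\|\Big|\le\|[D,A_s]\|,\qquad \Big|\frac d{ds}\|[D,A_s]\|\Big|\le C\nu^2\|[x,A_s]\| .
$$
Thus $\|[x,A_s]\|+\nu^{-1}\|[D,A_s]\|$ grows at most at the exponential rate $C\nu$, in either direction of time.

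Choose $A_\tau=e_l$. Then $\|[x,A_s]\|\le C|l|\nu^{-1}e^{C\nu(\tau-s)}$ for $s\le\tau$. In $[W,d\Gamma(A_s)]$, commute the factor $\mathsf N_s(e_k)$ to the right. This produces $d\Gamma([e_k,[e_{-k},A_s]])$, whose norm is at most $2N|k|\,\|[x,A_s]\|$. Hence
$$
\frac d{ds}\|\mathsf N_s(A_s)\Phi_s\|\le\|[W,d\Gamma(A_s)]\Phi_s\|\le C\nu^2\|[x,A_s]\|\,\Sigma(s),
$$
where $\Sigma(s)=1+\sup_k\langle k\rangle^{-1}\|\mathsf N_s(e_k)\Phi_s\|$.

Initially $\|\mathsf N_0(A_0)\Phi_0\|=\|(1-p_0)A_0p_0\|_{\rm HS}\le\sqrt N$. Therefore
$$
\Sigma(\tau)\le2\sqrt N+C\nu\int_0^\tau e^{C\nu(\tau-s)}\Sigma(s)\,ds,\qquad\text{and so}\qquad \Sigma(\tau)\le2\sqrt Ne^{C\nu\tau}.
$$

Let $\mathcal N=d\Gamma(1-p_s)$ count the excitations. For $O$ off-diagonal with respect to $p_s$, we have the standard bound
$$
\|d\Gamma(O)\Phi\|\le C\|O\|_{\rm HS}\,\|(\mathcal N+1)^{1/2}\Phi\| .
$$
This is the bound for pair creation and annihilation operators [BPS, Lemma 3.1] after a particle–hole transformation. Use it with $O=[e_k,p_s]$ in $\frac d{ds}\langle\mathcal N\rangle=-\langle i[W,d\Gamma(p_s)]\rangle$. We obtain
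$$
\frac d{ds}\sqrt{\langle\mathcal N\rangle+1}\le C\lambda\,\Sigma(s)\min\big\{\sqrt N,\|[x,p_s]\|_{\rm HS}\big\}.
$$
Insert the bounds on $\Sigma$ and $\|[x,p_s]\|_{\rm HS}$, integrate, and apply (4.1).

*Part (b).* Take $w=\chi$ and a point $y$ with $|y|=2$. Let $\phi_1^+,\dots,\phi_N^+$ be normalized translates of a fixed smooth bump, rescaled to width $cN^{-1/3}$, with disjoint supports in $B(y,\frac14)$. Let $\mathcal I$ be the reflection $x\mapsto-x$, and put
$$
\phi_j^-=\mathcal I\phi_j^+,\qquad \varphi_j=2^{-1/2}(\phi_j^++\phi_j^-).
$$
By uniqueness, the Hartree orbitals stay even. Hence $\operatorname{Tr}\mathcal Ip_\tau=N$.

Let $P^\pm$ project onto the span of the freely evolved orbitals $e^{i\tau\Delta/2}\phi_j^\pm$, and let $P=P^++P^-$. For $\tau\le sN^{-1/2}$, the $r$-th moment of the distance of each of these orbitals from its initial centre is $O(N^{-r/6})$. Their mass outside $B(\pm y,\frac12)$ is therefore $O(N^{-\infty})$. The interaction equals one within each of these balls and zero between them. Thus
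$$
\big\|\big(w(x_1-x_2)-P_1^+P_2^+-P_1^-P_2^-\big)P_1P_2\big\|=O(N^{-\infty}).
$$
Duhamel's formula gives, up to an error $O(N^{-\infty})$ in norm,
$$
\Phi_\tau=2^{-N/2}\sum_{\varsigma\in\{\pm\}^N}e^{-i\tau E(\varsigma)}\bigwedge_{j=1}^Ne^{i\tau\Delta/2}\phi_j^{\varsigma_j},\qquad E(\varsigma)=\#\{i<j:\varsigma_i=\varsigma_j\}.
$$
Changing $\varsigma_j$ from $-$ to $+$ increases $E$ by $\sum_{i\ne j}\varsigma_i$. Averaging over the signs gives
$$
N^{-1}\operatorname{Tr}\mathcal I\gamma_\tau=(\cos\tau)^{N-1}+o(1).
$$
At $\tau=sN^{-1/2}$ this tends to $e^{-s^2/2}$. Since $\|\mathcal I\|=1$, the claim follows. ∎

## 5 Technical toolbox

### 5.1 Factorization of commutators

The following lemma extracts one gradient of $f$ from $[f,A]$. Its second part is a version of Peller's estimate for operator Lipschitz functions [Pe].

**Lemma 5.1.** (i) There are a measure $d\theta$, kernels $\zeta_\theta,\tilde\zeta_\theta$ and vectors $q_\theta$ such that, for all $f$ with spectrum in $|k|\ge N^{-2}$,
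$$
\begin{gathered}
{}[f,A]=\int\Big((\zeta_\theta*\nabla f)\,A^\theta+A^\theta\,(\tilde\zeta_\theta*\nabla f)\Big)d\theta,\\
\int\langle q_\theta\rangle^r\big(|\zeta_\theta|_*+|\tilde\zeta_\theta|_*\big)d\theta\le C_r\log(2N)\quad\text{for all }r.
\end{gathered} \tag{5.1}
$$
Here, depending on $\theta$, either $A^\theta=A$ or $A^\theta=e^{iq_\theta\cdot x}[x_j,A]e^{-iq_\theta\cdot x}$ for some $j$.

(ii) Suppose that $f$ vanishes at infinity, $\|\nabla f\|_{C^r}\le b$ and $\|f\|_\infty\le CbN\ell$. Then
$$
\|[f,A]\|_{(r)}\le C_r\kappa b\,\big(\|A\|_{(r)}+\|[x,A]\|_{(r)}\big). \tag{5.2}
$$

*Proof.* Decompose
$$
f=(1-\chi(D))f+\sum_{j\ge0}f_j,\qquad f_j=\big(\chi(2^jD)-\chi(2^{j+1}D)\big)f .
$$
The function $h(z)=z(1-\chi(z))/|z|^2$ has a Fourier transform that is $O(|q|^{-2})$ near zero and decays rapidly at infinity. In particular, $(1-\chi(D))f=\zeta*\nabla f$ with $|\zeta|_*\le C$. For this piece we write out the two terms of the commutator and take $A^\theta=A$.

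Consider $f_0$, and let $z=x-x'$. The kernel of $[f_0,A]$ is $(f_0(x)-f_0(x'))A(x,x')$. We split it using $1=\chi(z)+(1-\chi(z))$.

For the first part, choose a Schwartz function $\psi$ with $\psi*f_0=f_0$. Then
$$
\chi(z)\big(f_0(x)-f_0(x')\big)=z\cdot\int\nabla f_0(x-y)\Big(\chi(z)\int_0^1\psi(y-sz)\,ds\Big)dy .
$$
The expression in parentheses is a Schwartz function of $(y,z)$. Write it as $\int\zeta_q(y)e^{iq\cdot z}dq$, where $|\zeta_q|_*$ decays rapidly in $q$. Multiplying $A(x,x')$ by $z_ie^{iq\cdot z}$ produces the kernel of $e^{iq\cdot x}[x_i,A]e^{-iq\cdot x}$. So this part has the required form.

For the second part, write $1-\chi(z)=z\cdot h(z)$ and expand $h$ in its Fourier integral. Treat $f_0(x)$ and $f_0(x')$ separately, using that $f_0$ is the convolution of $\nabla f_0$ with a Schwartz function.

Rescaling gives the same representation for each $f_j$, with kernels acting on $\nabla f_j$ and bounds uniform in $j$. In (i), only $O(\log 2N)$ values of $j$ occur, and the projection onto $f_j$ can be absorbed in the kernels.

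In (ii), we use $\|e^{iq\cdot x}Oe^{-iq\cdot x}\|_{(r)}\le C_r\langle q\rangle^{2r}\|O\|_{(r)}$ and
$$
\sum_j\|\nabla f_j\|_{C^r}\le C_r\sum_j\min\{b,2^{-j}\|f\|_\infty\}\le C_rb\log(2N\ell)\le C_r\kappa b .
$$
This proves (5.2). ∎

### 5.2 Estimates for the modulated energy

In the rest of this section, $\rho$ is any density with $0\le\rho\le C$ and $\int\rho=N$. For $\bullet\in\{\flat,\sharp\}$, put
$$
\mathcal K_\bullet=\iint_{x\ne y}(u(x)-u(y))\cdot\nabla v_\bullet(x-y)\,d\sigma\,d\sigma . \tag{5.3}
$$
This is the derivative of $\mathcal E_\bullet$ when the particles and $\rho$ are transported by $u$.

**Lemma 5.2.** There is $C_1$ such that, with $\mathcal R=\mathcal E_\flat+\mathcal E_\sharp+C_1N$, the following hold for every configuration of distinct points.

(a) $\mathcal F+|\mathcal E_\sharp|\preceq\mathcal R$.

(b) If $|\hat w(k)|\le|k|^{-1}\langle k\rangle^{-1}$, then $\|w*\sigma\|_2^2+N\|w\|_2^2\preceq\mathcal F$.

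(c) $|\mathcal K_\flat|\preceq\mathcal F/\ell$ and $|\mathcal K_\sharp|\preceq\mathcal R/\ell$.

*Proof.* Let $v_1(x)=(1-e^{-|x|})/|x|$, so that $\hat v_1=4\pi|k|^{-2}\langle k\rangle^{-2}$. Put
$$
\mathcal E_1=\iint v_1\,d\sigma\, d\sigma\ge0,\qquad \mathcal P=\sum_{i\ne j}\frac{e^{-|x_i-x_j|}}{|x_i-x_j|}.
$$
Choose a Schwartz function $\psi\ge0$ with spectrum in the unit ball and $\psi\ge1$ on $B(0,2)$. The numbers $n_z$ of particles in the unit cubes satisfy
$$
\sum_zn_z^2\le C\Big\|\psi*\sum_j\delta_{x_j}\Big\|_2^2\le C\big(\|\psi*\sigma\|_2^2+N\big).
$$
Frequencies $|k|\le2N^{-2}$ contribute $O(1)$ to the right side. Hence
$$
\iint\langle x-y\rangle^{-4}\,d|\sigma|\,d|\sigma|\le C\min\{\mathcal E_1+N,\ \mathcal F\}. \tag{5.4}
$$
The function $h=v_\flat+v_0-v_1=e^{-|x|}/|x|-v_\sharp$ satisfies $|h|+|x||\nabla h|\le CK\langle x\rangle^{-4}$. With (2.7) and (5.4), this gives
$$
\mathcal E_1\preceq\mathcal F\preceq\mathcal E_1+N .
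$$
Part (b) now follows from Plancherel's theorem.

Next, use $v_\flat+v_\sharp=v_1+e^{-|x|}/|x|-v_0$ and the boundedness of $\rho$. This gives $\mathcal E_\flat+\mathcal E_\sharp\ge\mathcal E_1+\mathcal P-CN$. For large $C_1$, we thus have $\mathcal R\ge\mathcal E_1+\mathcal P+N$. By (5.4),
$$
\iint_{x\ne y}|x-y|^{-1}\langle x-y\rangle^{-4}\,d|\sigma|\,d|\sigma|\le C\mathcal R .
$$
Together with (2.7) and $\|\nabla u\|_\infty\le C/\ell$, this proves (a) and the bound on $\mathcal K_\sharp$.

For $\mathcal K_\flat$, write $v_\flat=v_1+h-v_0$. The last two terms are controlled by (5.4) and (2.7). For the first, assume that $\sigma$ is smooth and put $\phi=v_1*\sigma$. Then $4\pi\sigma=(\Delta^2-\Delta)\phi$ and $4\pi\mathcal E_1=\|\nabla\phi\|_2^2+\|\Delta\phi\|_2^2$. The contribution of $v_1$ equals
$$
2\int u\cdot\nabla\phi\,d\sigma=\frac1{2\pi}\Big(\langle\nabla\phi,\nabla(u\cdot\nabla\phi)\rangle+\langle\Delta\phi,\Delta(u\cdot\nabla\phi)\rangle\Big).
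$$
Integration by parts bounds this by $C\|\nabla u\|_{C^1}\mathcal E_1$. The kernels involved are bounded and continuous, so the bound extends to measures by mollification. ∎

### 5.3 Estimates from the Pauli principle

For real $w$, define on each particle-number sector
$$
\sigma_w(x)=d\Gamma(w(x-\cdot))-w*\rho(x).
$$
The dependence of $W$ on $x_i$ is through $g\,(v_\flat+v_\sharp)*(\sigma-\delta_{x_i})$ evaluated at $x_i$. Lemma 5.1(i) therefore gives
$$
[W,d\Gamma(A)]=g\int d\theta\iint A^\theta(z,z')\,a_z^*\big(\sigma_{w_\theta}(z)+\sigma_{\tilde w_\theta}(z')\big)a_{z'}\,dz\,dz'. \tag{5.5}
$$
Here $w_\theta=\zeta_\theta*\nabla(v_\flat+v_\sharp)$, and $\tilde w_\theta$ is defined in the same way. We have $|\hat w_\theta(k)|\le C|\zeta_\theta|_*|k|^{-1}\langle k\rangle^{-1}$. The same bound holds for $\zeta*\nabla v_\flat$, and for $v_\sharp$ with an absolute constant. Complex kernels are split into real and imaginary parts.

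**Lemma 5.3.** Let $w$ be real with $|\hat w(k)|\le|k|^{-1}\langle k\rangle^{-1}$, and put
$$
b(\beta)=\int\overline{\beta(z)}\,\sigma_w(z)\,a_z\,dz .
$$
Let $\alpha_x=O\delta_x$ and $\beta_x=O'\delta_x$ with $\|O\|_{(2)},\|O'\|_{(2)}\le1$. For normalized $\Psi\in L^2_{\rm a}(\mathbb R^{3N})$:

(a) $\displaystyle\int\|\sigma_w(x)a(\alpha_x)\Psi\|^2dx\preceq\langle\mathcal F\rangle$.

(b) $\displaystyle\int\Big(\|a^*(\alpha_x)b(\beta_x)\Psi\|^2+\|b^*(\alpha_x)a(\beta_x)\Psi\|^2\Big)dx\preceq\langle\mathcal F\rangle$.

*Proof.* Let
$$
\mathcal V^2=\int\|\sigma_w(x)\Psi\|^2dx+N\|w\|_2^2 .
$$
By Lemma 5.2(b), it suffices to bound both expressions by $C\mathcal V^2$. By approximation, we may assume that $w$ is bounded. Write $w_x=w(x-\cdot)$.

(a) We have
$$
\sigma_w(x)a(\alpha_x)=a(\alpha_x)\sigma_w(x)-a(w_x\alpha_x).
$$
The first term is controlled by $\|a(\alpha_x)\|\le C$. The operator with kernel $w(x-z)O(z,x)$ has norm at most $C\|w\|_2$, by Schur's test and Cauchy–Schwarz. So (2.1) controls the second term. This argument uses only bounds on $\sup_x\|O\delta_x\|$ and $\sup_x\|O^*\delta_x\|$.

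(b) We first show that
$$
\int\big(\|b(\alpha_x)\Psi\|^2+\|b^*(\alpha_x)\Psi\|^2\big)dx\le C\mathcal V^2. \tag{5.6}
$$
The left side is the sum of the squared Hilbert–Schmidt norms of $h\mapsto b(Oh)\Psi$ and $h\mapsto b^*(Oh)\Psi$. Since $\langle D\rangle^2O$ is bounded, it suffices to take $O=\langle D\rangle^{-2}$.

Let $\mathsf g(z)=e^{-|z|}/8\pi$ be the kernel of $\langle D\rangle^{-4}$. By the anticommutation relations, the left side of (5.6) equals
$$
\mathsf g(0)\int\|\sigma_w(z)\Psi\|^2dz-\iint\mathsf g(z-z')\,\big\langle a_{z'}\Psi,\ \mathcal D(z,z')\,a_z\Psi\big\rangle\,dz\,dz',
$$
where
$$
\mathcal D(z,z')=w(z-z')\sigma_w(z')+w(z'-z)\sigma_w(z)+w(z-z')w(z'-z).
$$
The terms quadratic in $\sigma_w$ have cancelled in the double integral.

The last term of $\mathcal D$ gives a one-body convolution operator of norm at most $C\|w\|_2^2$. The other two terms give, up to complex conjugation,
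$$
\int\langle\sigma_w(z)a(\mathsf C\delta_z)\Psi,a_z\Psi\rangle\,dz,
$$
where $\mathsf C$ is convolution with $\mathsf gw$. By the proof of (a), this is at most $C\|w\|_2\mathcal V\sqrt N\le C\mathcal V^2$. This proves (5.6).

Since $\|a^*(\alpha_x)\|\le C$, the first term in (b) is bounded by (5.6). For the second, write
$$
b^*(\alpha)a(\beta)=-a(\beta)b^*(\alpha)+\int\alpha(z)\overline{\beta(z)}\,\sigma_w(z)\,dz-\int\hat w(k)\,a^*(e^{ik\cdot x}\alpha)\,a(e^{ik\cdot x}\beta)\,\frac{dk}{(2\pi)^3}.
$$
The first term on the right is controlled by (5.6). The second is controlled by Schur's test for the kernel $|\alpha_x(z)||\beta_x(z)|$.

By Cauchy–Schwarz in $k$, the third term applied to $\Psi$ has squared norm at most
$$
C\|w\|_2^2\,\|\alpha_x\|^2\,\langle d\Gamma(|\beta_x|^2)\rangle .
$$
Since $\sup_z\int|\beta_x(z)|^2dx\le C$, its integral over $x$ is at most $CN\|w\|_2^2$. ∎

## Appendix A. Analysis of the Hartree solutions

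*Proof of Lemma 2.1.* Put $a_r(t)=\|\langle D\rangle^r\omega_t\|$. We argue by continuity on an interval in $[0,T]$ on which $S$ exists and $a_2\le2c_2$.

Derivatives of the density are sums of terms $\langle\omega\partial^\alpha\delta_x,\omega\partial^\beta\delta_x\rangle$. The map $x\mapsto\partial^\alpha\delta_x$ is $C^{1/4}$ with values in $H^{-|\alpha|-2}$. Hence
$$
\|\rho\|_{C^{1/4}}\le Ca_2^2,\qquad \|\nabla^{r-2}\rho\|_{C^{1/4}}\le C_ra_ra_{r-1}\quad(r\ge3). \tag{A.1}
$$

*The phase.* We have $|\nabla^r\chi(\ell D)v|\le C_r(\ell+|x|)^{-1-r}$. Using $\|\rho\|_\infty\le C$ and $\|\rho\|_1=N$, we obtain
$$
\begin{gathered}
\|\nabla V^{\rm mac}\|_\infty\le CgN^{1/3},\qquad \|\nabla^2V^{\rm mac}\|_\infty\le Cg\log(2N),\\
\|\nabla^rV^{\rm mac}\|_\infty\le C_rg\,\ell^{2-r}\quad(r\ge3).
\end{gathered}
$$
The characteristics solve $\ddot Z=-\nabla V^{\rm mac}(Z)$ with $Z_0(x)=x$ and $\dot Z_0=0$. Since $t\le c\ell/\log(2N)$, differentiating this equation in $x$ gives $\|\nabla Z-1\|_\infty\le\frac12$ for small $c$. By induction on $r\ge1$,
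$$
\|\nabla^rZ\|_\infty\le C_r\ell^{1-r},\qquad \|\nabla^r\dot Z\|_\infty\le C_r\ell^{-r}.
$$
Thus $Z_t$ is a diffeomorphism and $S$ can be continued. The velocity $u=\dot Z\circ Z^{-1}$ satisfies the stated bounds. It vanishes at infinity, as does $\nabla V$, because $\rho\in L^1\cap L^\infty$.

*The residual potential.* The kernel $(1-\chi(\ell D))v$ has the Coulomb singularity at the origin and decays rapidly beyond $|x|=\ell$. Direct integration and the usual Hölder estimate for the second derivatives of a Newtonian potential give
$$
\|\nabla V\|_\infty\le Cg\ell\,\|\rho\|_\infty,\qquad \|\nabla^rV\|_\infty\le Cg\log(2\ell)\,\|\nabla^{r-2}\rho\|_{C^{1/4}}\quad(r\ge2). \tag{A.2}
$$

*Momentum bounds.* Let $i\partial_t\psi=(\frac12D^2+L)\psi$, with $\psi_0$ a unit vector in the range of $p_0$. The Leibniz rule gives
$$
\frac d{dt}\|\psi\|_{H^r}\le C_r\Big(\ell^{-1}\|\psi\|_{H^r}+\sum_{j=1}^r\|\nabla^jV\|_\infty\|\psi\|_{H^{r-j}}\Big).
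$$
For $r=2$, (A.1) and (A.2) yield $a_2(t)\le c_2e^{Ct/\ell}\le\frac32c_2$ if $c$ is small. This closes the continuity argument.

For $r\ge3$, assume that $a_{r-1}$ is bounded. Then $\|\nabla^jV\|_\infty\le C_r/\ell$ for $j<r$, and $\|\nabla^rV\|_\infty\le C_ra_r/\ell$. The latter multiplies only $\|\psi\|_2=1$. Therefore
$$
a_r(t)\le c_r+C_r\ell^{-1}\int_0^ta_r(s)\,ds,
$$
and $a_r\le C_r$ by Grönwall's inequality. Inserting this in (A.1) and (A.2) completes the proof. ∎
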